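# Irrational exponents of L-systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let m(n,k,L) be the maximum size of a family of k-subsets of [n] whose pairwise intersections have sizes in L. Frankl proved in 1986 that for every rational α ≥ 1 there are k and L with m(n,k,L) = Θ(n^α). We show that irrational exponents also occur, in every real quadratic field. We also show that, up to a power of n, the functions m(n,k,L) realise the growth rate of every finite system of functional dependencies.

## 1. Introduction

An *(n,k,L)-system* is a family of k-subsets of [n] in which |F ∩ F′| ∈ L for all distinct members F, F′. Let m(n,k,L) be its maximum size. If m(n,k,L) = Θ(n^α) as n → ∞, then α is the *exponent* of (k,L).

**Previous results.** Deza, Erdős and Frankl [1] introduced the Δ-system method to study m(n,k,L); see the surveys [4, 10].

- Frankl [2] proved that every rational α ≥ 1 is an exponent.
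- For k ≤ 12 the exponent exists and is rational, by Frankl, Ota and Tokushige [3] and Tokushige [15].
- Kupavskii and Terekhov [11] recently unified the known upper bounds in a framework based on almost entropic matroids.
- Tokushige [17] disproved Füredi's conjecture relating exponent and rank, using systems with exponents 4j/3.

Frankl's theorem left open whether an exponent can be irrational. The lack of any example is recorded in [16], and to our knowledge none has been found since. We settle this question.

**Theorem 1.** For every real quadratic field K there are k, L and an irrational α ∈ K such that m(n,k,L) = Θ(n^α).

A *closure system* on a finite nonempty set E is an intersection-closed family 𝓜 ⊆ 2^E containing E. An *𝓜-code* is a set C ⊆ [n]^E such that the agreement set {i : x_i = y_i} lies in 𝓜 for all x, y ∈ C. Let f_𝓜(n) be the maximum size of an 𝓜-code. Theorem 1 follows immediately from the next two results.

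**Theorem 2.** For every real quadratic field K there are a closure system 𝓜 and an irrational α ∈ K with f_𝓜(n) = Θ(n^α).

**Theorem 3.** For every closure system 𝓜 there are k, L and t ∈ ½ℤ with m(n,k,L) = Θ(n^t f_𝓜(n)).

We do not decide whether every (k,L) has an exponent, which remains open [14]. By Theorem 3 and (1) below, that problem is equivalent to its analogue for arbitrary closure systems. Our values of k are very large.

**Method and credit.** Kernels of large Δ-systems inherit the intersection restrictions of a family. One can therefore classify the finite structure formed by the kernels instead of the family itself. Zhang and Feng [19] use this principle for d-wise intersecting families. We use it in Füredi's form [6], and we design L so that every large kernel structure contains a prescribed one. The classification uses modular polynomials in the spirit of Frankl and Wilson [5].

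Entropy bounds for functional dependencies are standard [7]. Matúš [13] showed that the closed entropy cone is not polyhedral, but this alone does not give a rational linear program with irrational value. We construct one by encoding a self-similar word in operator identities. Encoding operator identities by entropy goes back to Kühne and Yashfe [9, 18], and extracting common information to Makarychev, Makarychev, Romashchenko and Vereshchagin [12]. The main new step is a renormalisation whose errors grow by an *absolute* factor per step, while their weights decay as fast as we wish.

## 2. Preliminaries

Nothing in this section is new.

**Codes.** Write cl(I) for the smallest closed set containing I. A list of rules I → J defines the closure system of all sets that contain J whenever they contain I. Its codes are those on which the coordinates in I determine those in J, for each rule.

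Partitioning the alphabet and taking products of codes give, for f = f_𝓜 and positive integers c, n, n′,

f(n) ≤ f(cn) ≤ c^{|E|} f(n),  f(nn′) ≥ f(n) f(n′).

By Fekete's lemma, α(𝓜) = lim log_n f(n) exists, and f(n) ≤ n^{α(𝓜)}. The direct sum of two closure systems on disjoint sets, whose members are the unions of one member of each, has f_{𝓜⊕𝓜′} = f_𝓜 f_{𝓜′}.

**Füredi's theorem [6].** For every k there is c_k > 0 such that every k-uniform family 𝓕 has a k-partite subfamily 𝓕\* of size at least c_k|𝓕| with the following properties. Every intersection of two distinct members of 𝓕\* is the kernel of a Δ-system with k+1 members in 𝓕\*. These intersections, read as sets of parts, form an intersection-closed family on [k].

Call a closure system on [k] *admissible* if its members other than [k] have sizes in L. A code for such a system gives a (kn,k,L)-system. Hence

(1)  m(n,k,L) = Θ( max { f_𝓛(n) : 𝓛 admissible } ).

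**Entropy.** A function h on the subsets of a finite set is *almost entropic* if it is a limit of nonnegative multiples of joint entropy functions of finite-valued random variables. Tuples denote unions. We define h(U|W) and I(U;W|Z) by the usual formulas.

The Ahlswede–Körner lemma ([12, Lemma 5], [8, Lemma 2]) states the following. Let (X,Y,Z) consist of N independent copies of a triple (x,y,z). Then there is a function W of (X,Y) such that H(X|W), H(Y|W) and H(X,Y|W) equal N·H(x|z), N·H(y|z) and N·H(x,y|z), up to o(N). Copy all other variables as well, divide by N, and pass to convergent subsequences. This gives:

**Lemma 4.** Let h be almost entropic, and let X, Y, Z be subsets of its ground set. Then h has an almost entropic extension by one element W such that

h(W|X) = I(Y;Z|X),  h(W|Y) = I(X;Z|Y),  I(X;Y|W) = I(X;Y|Z).

## 3. A self-similar linear model

Fix an integer a ≥ 2. Consider the substitution on binary words

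σ(0) = 1 0^a,  σ(1) = 11 0^{2a−1},

and its infinite fixed word u = u_0u_1u_2…. For a finite word w, let v(w) be the column vector counting its zeros and ones. Then v(σ(w)) = M v(w), where

$$M=(M_{cd})_{c,d\in\{0,1\}}=\begin{pmatrix}a&2a-1\\1&2\end{pmatrix}.$$

Let θ be the smaller root of x² − (a+2)x + 1. It is irrational, and 0 < θ < 1/a. Put

β = 1/(a+1−θ),  ℓ(v) = v_0 − (a−θ)v_1 = (v_0+v_1) − v_1/β.

A direct calculation gives ℓ(Mv) = θℓ(v).

Every nonempty prefix w of u equals σ(w′)w″, where w′ is a shorter prefix and |w″| ≤ 2a. Thus |ℓ(v(w))| ≤ θ|ℓ(v(w′))| + 2a², so ℓ is bounded on prefixes. Consequently

(2)  u_0 + … + u_{N−1} = βN + O(1).

**Operators.** Let 𝓡 be the ring of sequences (g_N), where g_N is an N × N matrix over 𝔽₂, modulo the ideal of sequences of bounded rank. Use the basis e_0, …, e_{N−1}. Let s(i) be the starting position of the block σ(u_i) in u = σ(u_0)σ(u_1)…. Define elements of 𝓡 as follows, for c ∈ {0,1}.

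- T is the cyclic shift e_i ↦ e_{i+1 mod N}.
- P_c is the coordinate projection onto the positions i with u_i = c.
- Q_c is the coordinate projection onto the positions s(i) < N with u_i = c, and Q = Q_0 + Q_1.
- S sends e_i to e_{s(i)} if s(i) < N, and to 0 otherwise. Its transpose is S^⊤.

Apart from the first, blocks start exactly at the ones preceded by a zero. The next letter tells the two kinds of block apart. So in 𝓡,

(3)  P_0 = 1 + P_1,  Q = P_1 T P_0 T⁻¹,  Q_1 = Q T⁻¹ P_1 T,  Q_0 = Q + Q_1.

The matrix T(1+Q) kills the basis vectors at block starts, including e_0, and shifts all others. It is therefore nilpotent, and we may put

(4)  T′ = Q (1 + T(1+Q))⁻¹ T.

Expanding the inverse as a geometric series shows that T′e_{s(i)} = e_{s(i+1)} when s(i+1) < N. Hence ST and T′S differ on at most two basis vectors. We obtain

(5)  ST = T′S,  SP_c = Q_cS,  Q_c = (SP_c)S^⊤.

Number the letters within a block from 0. Classifying positions by their place in their block gives

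(6)  P_c = Σ T^j Q_d T^{−j},

summed over the pairs (d,j) for which letter j of σ(d) is c. The summands are pairwise orthogonal idempotents in 𝓡. Exactly M_{cd} of them involve Q_d.

The expressions in (3)–(5) do not depend on a. This is essential below.

**Forms.** Let 𝓡₀ ⊂ 𝓡 be a finite set containing 0, 1 and every element that occurs in evaluating (3)–(6), including intermediate sums, products and inverses. Let Φ be the finite set of formal expressions

g_1X_1 + g_2X_2 + g_3X_3 + g_4X_4,  g_i ∈ 𝓡₀.

Fix matrix representatives for 𝓡₀, using the obvious ones for 0, 1 and P_1. Substitute independent uniform vectors of 𝔽₂^N for X_1, …, X_4. Let ρ_N be the resulting entropy function on Φ, in bits. By (2),

(7)  ρ_N(X_1) = N,  ρ_N(Φ) = 4N,  ρ_N(P_1X_1) = βN + O(1).

Call a triple (U,W,Z) of subsets of Φ a *model relation* if I(U;W|Z), evaluated in ρ_N, stays bounded as N → ∞. The case U = W covers conditional entropies. In particular, every 𝓡-linear expression of one form in terms of others gives a model relation. Define

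D(h) = Σ I_h(U;W|Z), summed over all model relations.

This is a linear functional of h with integer coefficients, and D(ρ_N) = O(1).

## 4. An irrational information inequality

**Proposition 5.** If a is sufficiently large, there is a constant C_a such that every almost entropic h on Φ satisfies

|h(P_1X_1) − β h(X_1)| ≤ C_a D(h).

Put ε = D(h). Every model relation holds for h with error at most ε. We will repeatedly extend h by Lemma 4, which does not change ε.

Given η ≥ ε, we write

- U ≼ W if h(U|W) = O(η);
- U ≈ W if U ≼ W and W ≼ U;
- U ⊥ W | Z if I(U;W|Z) = O(η).

**In this section, implied constants are absolute unless marked O_a.** In particular, they do not depend on a or 𝓡₀.

The relation ≼ is transitive and compatible with forming tuples. Shannon's inequalities also give the following rules.

- **(S1)** If U ⊥ W | Z, U′ ≼ (U,Z) and W′ ≼ (W,Z), then U′ ⊥ W′ | Z and U ⊥ W | (Z,U′,W′).
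- **(S2)** If U ≼ (Z,W), U ≼ (Z,W′) and W ⊥ W′ | Z, then U ≼ Z.
- **(S3)** If U ≼ (Z,W), (U,Z) ≼ W′ and W ⊥ W′, then U ≼ Z. We call this *discarding* W.

For (S2), use h(U|Z) ≤ h(U|Z,W) + h(U|Z,W′) + I(W;W′|Z).

### 4.1 Observables

An *observable* is a quadruple A = (A_1, …, A_4) of subsets of the current ground set such that

A_i ≼ X_i and A_i ≼ (A_j, X_i+X_j) for all i ≠ j.

The model to keep in mind is a single linear map applied to each X_i. Relations between observables are meant componentwise. Put |A| = h(A_1). The next lemma constructs the analogue of composing this map with g.

**Lemma 6.** Let A be an observable and g ∈ 𝓡₀. In an almost entropic extension there is an observable B such that

(8)  (A_i, X_i+gX_j) ≈ (B_j, X_i+gX_j) for all i ≠ j.

*Proof.* Fix j. For i ≠ j put Z_i = X_i+gX_j and Y_i = (A_i,Z_i). Then Y_i ≼ (X_i,X_j). For distinct i, l ≠ j we have Y_l ≼ (Y_i, X_i+X_l) and X_i+X_l ⊥ (X_i,X_j). Thus (S1) gives

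(9)  Y_i ⊥ Y_l | X_j and X_j ⊥ Y_l | Y_i.

Apply Lemma 4 to (X_j,Y_i,Y_l) for one such pair i, l. We obtain B_j with

B_j ≼ X_j,  B_j ≼ Y_i,  X_j ⊥ Y_i | B_j.

By (S1), X_j ⊥ Y_i | (B_j,Z_i). Since A_i ≼ (X_j,Z_i) and A_i ≼ Y_i, rule (S2) gives A_i ≼ (B_j,Z_i). This proves (8) for the chosen i.

Now let l be any index other than i and j. By (9), X_j ⊥ Y_i | Y_l, so (S2) gives B_j ≼ Y_l. Also

A_l ≼ (A_i, X_i+X_l) ≼ (B_j, Z_l, X_i+X_l).

Discard X_i+X_l, which is independent of (X_l,X_j). This proves (8) for l.

Do this for each j. Finally, for distinct i, j, l,

B_l ≼ (A_i, X_i+gX_l) ≼ (B_j, X_j+X_l, X_i+gX_j).

Discard X_i+gX_j, which is independent of (X_j,X_l). So B is an observable. ∎

Write Ag for any observable satisfying (8).

**Lemma 7.** The following hold whenever the ring elements involved lie in 𝓡₀.

1. If A ≼ A′, then Ag ≼ A′g. In particular, Ag is unique up to ≈.
2. A1 ≈ A and (Ag)g′ ≈ A(gg′).
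3. A(g+g′) ≼ (Ag, Ag′).
4. (Ag)_j ≼ gX_j, h(A_j) = |A| + O(η), and |Ag| ≤ |A| + O(η).

*Proof.* (1) With Z = X_i+gX_j, we have (Ag)_j ≼ (A_i,Z) ≼ (A′_i,Z) ≼ ((A′g)_j,Z). Discard Z, which is independent of X_j.

(2) A itself satisfies (8) for g = 1. For distinct i, j, l put

Z = X_i+gX_l,  Z′ = X_l+g′X_j,  Z″ = X_i+gg′X_j.

Then (Z,Z′) ≈ (Z″,Z′). Two applications of (8) give (A_i,Z″,Z′) ≈ (((Ag)g′)_j,Z″,Z′). Discard Z′, which is independent of (X_i,X_j). So (Ag)g′ satisfies (8) for gg′.

(3) Let i, j, l, l′ be distinct. Put R = X_i+X_l+X_{l′} and Z = (A_l,A_{l′},R). We have A_i ≼ (Z,X_l) and A_i ≼ (Z,X_{l′}). By (S1), X_l ⊥ X_{l′} | Z. Hence A_i ≼ Z by (S2). The three forms in

Ω = (X_l+gX_j, X_{l′}+g′X_j, X_i+(g+g′)X_j)

sum to R. Therefore

(A(g+g′))_j ≼ (A_i,Ω) ≼ (A_l,A_{l′},Ω) ≼ ((Ag)_j,(Ag′)_j,Ω).

Discard Ω, which is independent of X_j.

(4) By (8), (Ag)_j ≼ (X_i,gX_j), and X_i can be discarded. Since (Ag)_j ⊥ X_i+gX_j, relation (8) also gives h((Ag)_j) ≤ h(A_i) + O(η) for all i ≠ j. Taking g = 1 shows that the values h(A_j) agree up to O(η). The last assertion follows. ∎

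By parts 2 and 4, |A(gg′)| ≤ |Ag| + O(η). Likewise |Ag| = |A| + O(η) when g, g⁻¹ ∈ 𝓡₀.

Call A *g-invariant* if Ag ≼ A. Parts 1–3 show that invariance under g and g′ implies invariance under g+g′ and gg′. It also passes to inverses: if g is invertible, then Ag ≼ A and |Ag| = |A| + O(η) give Ag ≈ A, and hence A ≈ Ag⁻¹. Each of these three operations multiplies the error by an absolute constant.

### 4.2 Renormalisation

Call A *η-stable* if, for all i ≠ j and g ∈ {1,T,P_1},

h(A_i|X_i) ≤ η and h(A_i | A_j, X_i+gX_j) ≤ η.

By (8) and discarding, this is equivalent, up to an absolute factor in η, to A being an observable invariant under T and P_1. Put v(A) = (|AP_0|, |AP_1|). This is well defined up to O(η).

**Lemma 8.** There is an absolute constant Λ ≥ 1 with the following property. If η ≥ ε and A is η-stable, then A′ = AS is Λη-stable, and

v(A) = M v(A′) + O_a(η).

*Proof.* By (3) and (4), Q_1 and T′ arise from 1, T and P_1 by a number of sums, products and inversions that does not depend on a. So A is invariant under Q_1 and T′, with error O(η). By (5),

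A′T ≈ (AT′)S ≼ A′ and A′P_1 ≈ (AQ_1)S ≼ A′.

This proves the first assertion. In the rest of the proof, errors may depend on a.

The identities SP_c = Q_cS and Q_c = (SP_c)S^⊤ give inequalities in both directions between |A(SP_c)| and |AQ_c|. Thus

|A′P_c| = |AQ_c| + O(η).

Let q = T^jQ_dT^{−j} be a summand in (6). Since AT^j ≈ A and T^{−j} is invertible, |Aq| = |AQ_d| + O_a(η). Also A is q-invariant and q = qP_c, so Aq ≈ (Aq)P_c ≼ AP_c. Conversely, Lemma 7(3) shows that the observables Aq jointly determine AP_c.

By Lemma 7(4), (Aq)_1 ≼ qX_1. The summands q are orthogonal idempotents, so model relations make the forms qX_1 mutually independent up to O_a(ε). Consequently

|AP_c| = Σ_q |Aq| + O_a(η) = Σ_d M_{cd}|A′P_d| + O_a(η). ∎

*Proof of Proposition 5.* Take a ≥ 2Λ, so that θΛ < 1/2. The observable A⁽⁰⁾ = (X_1, …, X_4) is ε-stable. Iterating Lemma 8 gives Λ^ν ε-stable observables A^{(ν)} for ν ≥ 0. With v^{(ν)} = v(A^{(ν)}),

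ℓ(v^{(ν)}) = θ ℓ(v^{(ν+1)}) + O_a(Λ^ν ε).

The entries of v^{(ν)} lie between 0 and h(X_1) + O(Λ^ν ε). Hence θ^ν ℓ(v^{(ν)}) → 0, and

|ℓ(v⁽⁰⁾)| = O_a( ε Σ_ν (θΛ)^ν ) = O_a(ε).

The quadruple (gX_j)_j satisfies (8) for A⁽⁰⁾. So v⁽⁰⁾ = (h(P_0X_1), h(P_1X_1)) + O(ε). Model relations give h(P_0X_1) + h(P_1X_1) = h(X_1) + O(ε). Therefore ℓ(v⁽⁰⁾) = h(X_1) − h(P_1X_1)/β + O_a(ε), which proves the proposition. ∎

## 5. Proof of Theorem 2

Write K = ℚ(√δ), with δ > 1 squarefree. Choose a solution of Pell's equation x² − δy² = 1 with x large, and put a = 2x−2. Then (a+2)² − 4 = 4δy², so β is an irrational element of K.

Take C_a in Proposition 5 to be an integer, and set J(h) = h(P_1X_1) − C_a D(h). By that proposition and (7),

(10)  J(h) ≤ β h(X_1) for all almost entropic h, and J(ρ_N) = βN + O(1).

The functional J has integer coefficients. Replace each term +h(W) by h(Φ) − h(Φ|W), and each term −h(U) by −h(U|∅). Add h(Φ) − h(Φ|∅) four times. This gives

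J(h) = p·h(Φ) − Σ_{t=1}^s h(U_t|W_t), with p ≥ 4 and U_t, W_t ⊆ Φ.

The ground set of 𝓜 consists of Φ and new elements y_t, z_{t,1}, …, z_{t,p} for 1 ≤ t ≤ s. Write Z_t = {z_{t,1}, …, z_{t,p}}. The rules are

z_{t,i} → y_t,  Φ ∪ {y_t} → Z_t,  W_t ∪ Z_t → U_t.

We show that f_𝓜(n) = Θ(n^{s+β/p}).

**Upper bound.** Let h be the entropy function, to base n, of a uniformly random word of an 𝓜-code C. Each coordinate has entropy at most 1. The first and third rules give

h(U_t|W_t) + h(y_t|Φ) ≤ h(Z_t) ≤ h(y_t) + p(1−h(y_t)) ≤ p − (p−1)h(y_t|Φ).

So h(y_t|Φ) ≤ 1 − h(U_t|W_t)/p. By the second rule and (10),

log_n |C| ≤ h(Φ) + Σ_t h(y_t|Φ) ≤ s + J(h)/p ≤ s + β/p.

**Lower bound.** Let N = ⌊log₂ n⌋, and use the linear model for the coordinates in Φ. The integer d_t = ρ_N(U_t|W_t) is at most 4N ≤ pN. There are d_t linear functionals of (X_1, …, X_4) which, together with W_t, determine U_t. Split them into p groups of size at most ⌈d_t/p⌉.

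Let y_t consist of N − ⌈d_t/p⌉ new free bits. Let z_{t,i} consist of y_t and the i-th group. All rules hold, and every coordinate takes at most 2^N ≤ n values. The binary logarithm of the number of words is

4N + Σ_t (N − ⌈d_t/p⌉) = sN + J(ρ_N)/p + O(1) = (s+β/p)N + O(1). ∎

## 6. Proof of Theorem 3

Let 𝓜 be a closure system on [r], and put α = α(𝓜). We may assume that

(11)  ⌈α⌉ − α < 1/2.

Otherwise, take the direct sum with the system on six elements x_1, x_2, x_3, x_{12}, x_{13}, x_{23} with rules x_{ij} → {x_i,x_j} and {x_i,x_j} → x_{ij}. That system has f = Θ(n^{3/2}), by the Loomis–Whitney inequality and the code with x_1, x_2, x_3 free in an alphabet of size ⌊√n⌋.

Assuming (11), we construct k and L with m(n,k,L) = Θ(n^{4r} f_𝓜(n)).

### 6.1 Construction and lower bound

Let V consist of 6r *labels* y_j, y′_j, t_j, z_{j,1}, z_{j,2}, z_{j,3}, for j ∈ [r]. Let B be the set of the 4r labels t_j and z_{j,i}. The triples {t_j,y_j,y′_j} are *lines*. A subset of V is *free* if it has 1, 2 or 3 elements and is not a line.

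Put b = 4r + ⌈α⌉, and let G be a set of b−1 further elements. Define a closure system 𝓝 on V ∪ G by these rules.

- **(R1)** Any two labels of a line imply the third.
- **(R2)** B ∪ {y_i : i ∈ I} → y_j whenever j ∈ cl_𝓜(I).
- **(R3)** A free set of size c, together with any b−c elements of G, implies everything.
- **(R4)** V → G.

**Claim.** f_𝓝(n) = Ω(n^{4r} f_𝓜(n)).

Take a largest 𝓜-code over ℤ_n. For each of its words x, choose the coordinates in B arbitrarily in ℤ_n, and put

y_j = x_j + z_{j,1} + z_{j,2} + z_{j,3},  y′_j = y_j + t_j.

This gives n^{4r}f_𝓜(n) ≤ n^b words satisfying (R1) and (R2).

For fixed x, the coordinates in a free set are uniform and independent. Indeed, different indices j use independent choices, and a free set that meets the j-th line contains at most two of its labels and omits some z_{j,i}. So at most n^{b−c} words take given values on a free c-set.

Append to each word independent uniform coordinates in [κn], indexed by G, where κ is a large constant. Then (R4) holds. For each instance of (R3), a given word violates it together with some other word with probability at most κ^{−(b−c)} ≤ 1/κ. Delete all words involved in a violation. For large κ, at least half the words remain in expectation. Since f_𝓝(κn) = O(f_𝓝(n)), the claim follows.

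**Weights.** Choose distinct primes p_v > 2|V| for v ∈ V. Put Π = ∏ p_v, and choose a prime q > 2bΠ. For sufficiently large N₀, the Chinese remainder theorem gives distinct integers w_v ∈ [N₀, 2N₀) with

w_v ≡ 0 (mod q),  w_v ≡ 1 (mod p_v),  w_v ≡ 0 (mod p_u) for u ≠ v.

Give v ∈ V weight w_v, and give each element of G weight Π. Let k be the total weight. Let L be the set of weights of the members of 𝓝 other than V ∪ G.

Repeating each coordinate as often as its weight turns an 𝓝-code into a code for an admissible system. By (1), this proves the lower bound.

### 6.2 Classification of large kernel structures

Let 𝓛 be any admissible closure system on [k], and let C be an 𝓛-code with |C| > n^{b−1/2}. We prove

(12)  |C| ≤ n^{4r} f_𝓜(n).

This finishes the proof by (1), because (11) implies n^{b−1/2} = o(n^{4r} f_𝓜(n)).

From now on, closures refer to 𝓛, and F ∨ F′ = cl(F ∪ F′). Call cl(S) *principal* if |S| ≤ 1. Let h be the entropy function, to base n, of a uniformly random word of C. Then h(cl(S)) = h(S) ≤ |S| and h([k]) > b − 1/2.

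**Lemma 9.** Let ψ be a function from 2^{[k]} to a field, given by a polynomial of degree at most d in the indicator variables. If F ⊆ H are closed and ψ(H) ≠ 0, then ψ(cl(F ∪ S)) ≠ 0 for some S ⊆ H with |S| ≤ d.

*Proof.* Write ψ(H′) = Σ c_S, summed over S ⊆ H′ with |S| ≤ d. Group the terms according to Y = cl(F ∪ S). For every closed H′ ⊇ F this gives ψ(H′) = Σ_{Y ⊆ H′} c′_Y. Choose a minimal Y ⊆ H with c′_Y ≠ 0. Then ψ(Y) = c′_Y ≠ 0. ∎

The size of a closed set F is the weight of some member of 𝓝. Let λ(F) be the part of that member in V, and let γ(F) be its number of elements in G. Both are determined by |F|, since

|F| ≡ 1[v ∈ λ(F)] (mod p_v),  |F| ≡ γ(F)Π (mod q).

We call the elements of λ(F) the *labels of F*. The difficulty is that λ need not be monotone.

Let ω(F) be the total weight of λ(F). It is a multiple of q, and 0 ≤ |F| − ω(F) < q/2. Therefore ω inherits from cardinality both monotonicity and the inequality

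(13)  ω(F ∨ F′) + ω(F ∩ F′) ≥ ω(F) + ω(F′).

A closed set has a label exactly when ω ≥ N₀, and at least two labels exactly when ω ≥ 2N₀. Both properties pass to closed supersets.

**Step 1: entropy bounds.** Suppose that the labels of every closed superset of F include a free c-set. Then

(14)  h(F) > c − 1/2.

To see this, apply Lemma 9 over 𝔽_q to ψ(H) = ∏_{j=0}^{b−c−1} (|H| − jΠ). On closed sets, ψ(H) ≠ 0 exactly when γ(H) ≥ b−c. This holds for H = [k]. So γ(cl(F ∪ S)) ≥ b−c for some S with |S| ≤ b−c. By (R3), cl(F ∪ S) has size k. Thus h([k]) ≤ h(F) + b − c, proving (14).

In particular, a closed set with a label has entropy greater than 1/2. One with at least two labels has entropy greater than 3/2. Hence a principal set has at most one label.

**Step 2: points.** A *v-point* is a minimal closed set having the label v. Lemma 9, applied to ψ(H) = |H| mod p_v and F = cl(∅), shows that it is principal. So v is its only label. A *point* is a v-point for some v.

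Suppose that X and X′ are points and that X ∩ X′ has a label. We show that they lie in a common point. For H = X ∨ X′, submodularity gives h(H) < 1 + 1 − 1/2. So H has exactly one label. Choose a point X″ ⊆ H with that label. Then ω(X″) = ω(H), and (13) gives ω(X ∩ X″) = ω(X). Thus X ∩ X″ has the label of X, and minimality gives X ⊆ X″. Likewise X′ ⊆ X″.

Let 𝓧 be the set of inclusion-maximal points. Their pairwise intersections have no labels, and so have size less than q/2. Each point has size at least N₀, while k < 2|V|N₀ + q/2. Since N₀ is large, |𝓧| ≤ 2|V|.

**Step 3: every label has a carrier.** We claim that, for all closed F and all v ∈ V,

(15)  1[v ∈ λ(F)] = #{X ∈ 𝓧 : λ(F ∩ X) = {v}}.

First let F be principal. If F has no label, neither has any F ∩ X. Otherwise F contains a point Y with its label, and Y ⊆ X for some X ∈ 𝓧. Since Y ⊆ F ∩ X ⊆ F, the set F ∩ X has that same label. For any other X′ ∈ 𝓧, apply (13) to Y and F ∩ X′:

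ω(F ∩ X′) ≤ ω(F) − ω(Y) + ω(Y ∩ X′) = 0.

So (15) holds for principal F.

It follows that the linear function |F| − Σ_{X∈𝓧} |F ∩ X| vanishes modulo p_v on principal sets. By Lemma 9, it vanishes on all closed sets. This gives (15) modulo p_v, and |𝓧| < p_v gives equality.

Taking F = [k] shows that each label v belongs to exactly one maximal point. Call it X_v. For v ∈ λ(F), there is a unique u with λ(F ∩ X_u) = {v}. Call u the *carrier of v in F*. We have the following facts.

- Distinct labels have distinct carriers.
- If u carries v, then w_u ≥ w_v, by monotonicity of ω.
- X_v ⊆ F if and only if v ∈ λ(F) and v is its own carrier, by minimality of X_v.

**Step 4: lines fix their carriers.** We claim that

(16)  if X_{t_j} ⊆ F and y_j ∈ λ(F), then X_{y_j} ⊆ F.

Drop the index j. By (R1), both y and y′ are labels of F. Let v be either of them, and let u be its carrier in F. Then u ≠ t, since t carries itself.

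Put H = X_t ∨ (F ∩ X_u) ⊆ F. Since H ∩ X_u = F ∩ X_u, the set H has labels t and v. By (R1), it also has the third label of the line. Let u′ be the carrier of that label in H. Then t, u, u′ are distinct, and H ∩ X_{u′} has a label. By submodularity and Step 1,

h(X_t ∨ X_u ∨ X_{u′}) ≤ h(X_t ∨ X_u) + h(X_{u′}) − h(H ∩ X_{u′}) < 5/2.

Every closed superset of X_t ∨ X_u ∨ X_{u′} has labels t, u, u′. By (14), this triple is not free. So it is the line through t, and u ∈ {y,y′}.

Thus the carriers of y and y′ in F are y and y′, in some order. Their weights are distinct, and a carrier is at least as heavy as the label it carries. So each carries itself, which proves (16).

**Step 5: recovering an 𝓜-code.** Each X_v is principal and has positive entropy, so X_v = cl({e_v}) for some e_v ∈ [k]. Partition C into at most n^{4r} classes according to the coordinates e_v with v ∈ B.

Take two words in one class. Let F be their agreement set, and put I = {j : e_{y_j} ∈ F}. Then λ(F) contains B ∪ {y_i : i ∈ I}.

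If j ∈ cl_𝓜(I), then y_j ∈ λ(F) by (R2), and so j ∈ I by (16). Hence I ∈ 𝓜. If I = [r], then (R1) and (R4) give |F| = k, so the two words are equal.

Projection onto the coordinates e_{y_1}, …, e_{y_r} therefore maps each class injectively onto an 𝓜-code. This proves (12) and Theorem 3. Together with Theorem 2, it proves Theorem 1. ∎
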